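# Inscribing topological spheres with regular simplices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A simplex is inscribed in a set if all of its vertices belong to the set. We prove that every topological 2-sphere in $\mathbb R^3$, however wild, has an inscribed regular tetrahedron. More generally, if $n+1$ is a prime power, then every compact set separating $\mathbb R^n$ has an inscribed regular $n$-simplex, and the simplex can be taken at least as large as the one inscribed in any ball that the set encloses.

&nbsp;

Say that a compact set $X\subset\mathbb R^n$ *encloses* a point $o$ if $o$ lies in a bounded component of $\mathbb R^n\setminus X$. By the Jordan–Brouwer theorem, every topologically embedded $(n-1)$-sphere encloses some point. Must such a sphere contain the vertices of a regular $n$-simplex? In the plane it must, and in fact Meyerson [10], E. Kronheimer and P. Kronheimer [8], and Nielsen [11] showed that a Jordan curve contains triangles of every shape. In higher dimensions, Gromov [5] inscribed a simplex of any prescribed shape in a *smooth* hypersurface bounding a region of nonzero Euler characteristic. See [4] and [9] for further results on smooth hypersurfaces. For topological spheres in $\mathbb R^3$, Blagojević and Ziegler [1] found an inscribed tetrahedron in which the edges of a 4-cycle have one common length and the two remaining edges have another. To our knowledge, it has not been known whether all six edges can be made equal.

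It is only the last vertex that causes trouble. Move a small round sphere along a path from an enclosed point to a faraway point. The argument of Yamabe and Yujobô [15] shows that at some moment $X$ contains the endpoints of $n$ mutually perpendicular radii of this sphere, and these are $n$ equidistant points. A small regular simplex with $n+1$ vertices need not exist, as a round $X$ shows. One can approximate $X$ by smooth hypersurfaces and apply Gromov's theorem, but that theorem does not control the size of the simplices, which might shrink to a point.

We settle the question in $\mathbb R^3$, and in every dimension $n$ for which $n+1$ is a prime power, with a sharp lower bound on the size. The plan of the proof comes from Wu's theorem [14] on equilateral polygons inscribed in smooth knots. Wu pins one vertex at a base point and observes that, if no polygon exists, a certain map to a sphere has degree zero. He then shows that the degree is nonzero by examining very small configurations, where the tangent line at the base point controls everything. Our sets need not have a tangent plane anywhere. We therefore pin a vertex to a *path* crossing $X$. At small sizes we can exchange the pinned vertex for the center of the simplex, and then symmetry does the work of the tangent plane.

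Symmetry was used to dispense with smoothness in [1], and for equilateral triangles in [9]. Lemma 4 below is a calculation of the kind made by Volovikov [12] and Karasev [6, 7] for Knaster's problem and for smooth convex bodies. The other dimensions remain open; see Remark 6 and Conjecture 7.

**Theorem 1.** *Let $n\ge2$, and suppose that $n+1$ is a prime power. Let $X\subset\mathbb R^n$ be a compact set enclosing a point $o$, and put $r=\operatorname{dist}(o,X)$. Then $X$ contains the vertices of a regular $n$-simplex of circumradius at least $r$.*

*In particular, every topological 2-sphere in $\mathbb R^3$ has an inscribed regular tetrahedron.*

*Proof.* Fix $0<\epsilon<r$. It is enough to find an inscribed regular simplex of circumradius at least $\epsilon$. Indeed, $X$ is compact, so we can then let $\epsilon\to r$ and pass to a convergent subsequence.

Write $n+1=p^k$, and let $G$ be the group $(\mathbb Z/p)^k$, written multiplicatively. All cohomology will have coefficients in $\mathbb F_p$. Take a regular simplex centered at the origin, whose vertices are unit vectors $v_h$ indexed by $h\in G$. For each $g\in G$, the permutation $v_h\mapsto v_{gh}$ extends to an orthogonal map of $\mathbb R^n$, which we also call $g$. This map has determinant $1$. For odd $p$ the reason is that its order is odd. For $p=2$ we have $k\ge2$, and each $g\ne1$ permutes the vertices by an even number $2^{k-1}$ of transpositions. Thus $G\subset SO(n)$.

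Let $\Omega$ be the component of $\mathbb R^n\setminus X$ containing $o$, and set
$$
f(x)=\begin{cases}-\operatorname{dist}(x,X),&x\in\Omega,\\ \phantom{-}\operatorname{dist}(x,X),&x\notin\Omega.\end{cases}
$$
Since $\partial\Omega\subset X$, the function $f$ is continuous, and its zero set is $X$. Put $I=[0,1]$. Choose a path $\gamma:I\to\mathbb R^n$ from $o$ to a point far away from $\Omega\cup X$. Then
$$
f<0\ \text{ on the closed $\epsilon$-ball about }\gamma(0),\qquad
f>0\ \text{ on the closed $\epsilon$-ball about }\gamma(1). \tag{1}
$$

Let $\mathbb R^G$ be the $(n+1)$-dimensional space with coordinates $y_h$, $h\in G$. For $0\le\lambda\le1$ and $s\ge\epsilon$, define
$$
F_{\lambda,s}:I\times SO(n)\to\mathbb R^G,\qquad
F_{\lambda,s}(t,\rho)_h=f\bigl(\gamma(t)+s\rho(v_h-\lambda v_1)\bigr).
$$
This map lists the values of $f$ at the vertices of a regular simplex of circumradius $s$. When $\lambda=0$ the center of the simplex is $\gamma(t)$. When $\lambda=1$ the vertex indexed by the identity $1\in G$ is $\gamma(t)$.

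Assume that $X$ has no inscribed regular simplex of circumradius at least $\epsilon$. Then all of these maps take values in $Y=\mathbb R^G\setminus\{0\}$, which is homotopy equivalent to $S^n$.

Call a map $F:I\times SO(n)\to Y$ *admissible* if its coordinate $F_1$ is negative for $t=0$ and positive for $t=1$. Such a map sends $\partial I\times SO(n)$ into $A=\{y\in Y: y_1\ne0\}$. The set $A$ has two components, both contractible. As $n\ge2$, it follows that $H^n(Y,A)\cong H^n(Y)\cong\mathbb F_p$. Fix a generator $\omega$ of this group, and define
$$
\deg F=F^*\omega\ \in\ H^n\bigl(I\times SO(n),\,\partial I\times SO(n)\bigr)\cong H^{n-1}(SO(n)).
$$
On an $(n-1)$-cycle $N$ in $SO(n)$, this class gives the mod $p$ degree of the map from the suspension of $N$ to $S^n$ determined by $F$. It is unchanged by a homotopy through admissible maps.

The vertex indexed by $1$ lies at distance $s(1-\lambda)$ from $\gamma(t)$. By (1), the map $F_{\lambda,s}$ is therefore admissible if $s=\epsilon$, and also if $\lambda=1$. Letting $\lambda$ go from $0$ to $1$, and then increasing $s$, we obtain
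$$
\deg F_{0,\epsilon}=\deg F_{1,\epsilon}=\deg F_{1,s}\qquad\text{for all } s\ge\epsilon. \tag{2}
$$
Lemma 2 will show that the right side vanishes for large $s$. Lemmas 3 and 4 will show that the left side does not vanish.

**Lemma 2.** *If $s$ is large enough, then $\deg F_{1,s}=0$.*

*Proof.* The set $\Omega\cup X\cup\gamma(I)$ is bounded. Take $s$ so large that $s\|v_h-v_1\|$ exceeds its diameter for every $h\ne1$. Then every coordinate of $F_{1,s}$ with $h\ne1$ is positive, while the remaining coordinate is $f(\gamma(t))$. Deform the positive coordinates linearly to the constant $1$. This is a homotopy through admissible maps, and it ends at a map independent of $\rho$. The degree of that map is pulled back from $H^n(I,\partial I)=0$. ∎

Let $\xi$ be the oriented $n$-plane bundle over the classifying space $BG$ determined by the inclusion $G\subset SO(n)$. Let $e\in H^n(BG)$ be its Euler class. Denote by $(E_j,d_j)$ the Serre spectral sequence of the oriented frame bundle of $\xi$. The structure group $SO(n)$ is connected, so
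$$
E_2^{a,b}=H^a(BG)\otimes H^b(SO(n)).
$$
In particular, $\deg F_{0,\epsilon}$ is an element of $E_2^{0,n-1}$.

**Lemma 3.** *The class $\deg F_{0,\epsilon}$ survives to $E_n$. Up to a nonzero scalar, $d_n$ sends it to the image of $e$ in $E_n^{n,0}$.*

*Proof.* Let $g\in G$ act on $SO(n)$ by $\rho\mapsto\rho g^{-1}$, on $\mathbb R^G$ by $(gy)_h=y_{g^{-1}h}$, and trivially on $I$. Because $\lambda=0$, we have
$$
F_{0,\epsilon}(t,\rho g^{-1})_h=f\bigl(\gamma(t)+\epsilon\rho v_{g^{-1}h}\bigr)=F_{0,\epsilon}(t,\rho)_{g^{-1}h}.
$$
So $F_{0,\epsilon}$ is equivariant. By (1), *all* of its coordinates are negative at $t=0$, and all are positive at $t=1$.

Let $S$ be the unit sphere of $\mathbb R^G$, and let $u\in S$ be the point whose coordinates are equal and positive. For $t$ near $0$, push the values of $F_{0,\epsilon}$ along straight segments toward $-u$. For $t$ near $1$, push them toward $u$. These segments stay in the open negative and positive orthants. After normalizing, we get an equivariant map
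$$
\Phi:(I,\partial I)\times SO(n)\to(S,\{-u,u\})
$$
which sends the end $t=0$ to $-u$ and the end $t=1$ to $u$. It is homotopic to $F_{0,\epsilon}$ through admissible maps. The inclusion $(S,\{-u,u\})\to(Y,A)$ is an isomorphism in cohomology, so we may regard $\omega$ as a generator of $H^n(S,\{-u,u\})$. Then $\Phi^*\omega=\deg F_{0,\epsilon}$.

Apply the Borel construction $EG\times_G(-)$. The map $\Phi$ becomes a map of pairs fibered over $BG$, and it induces a map between their Serre spectral sequences. We identify the two sequences.

The bundle $EG\times_G SO(n)$ is the oriented frame bundle of $\xi$, via $\rho\mapsto\rho^{-1}$. Hence the spectral sequence of $(I,\partial I)\times SO(n)$ is $(E_j,d_j)$, with all fiber degrees raised by one.

For the target, put $W=u^\perp$. The linear map $x\mapsto(\langle x,v_h\rangle)_{h\in G}$ is an equivariant isomorphism from $\mathbb R^n$ to $W$. The sphere $S$ is the suspension of the unit sphere $S(W)$, with poles $\pm u$. The quotient map
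$$
(I,\partial I)\times S(W)\to(S,\{-u,u\})
$$
is equivariant and is an isomorphism in relative cohomology. Hence the spectral sequence of $(S,\{-u,u\})$ is that of the sphere bundle of $\xi$, again with fiber degrees raised by one. It has two rows, in fiber degrees $1$ and $n$. The class $\omega$ survives to the $n$-th page, where it is sent to a nonzero multiple of $e$ in the lower row.

On the second page, the row of fiber degree $1$ is a copy of $H^*(BG)$ in both sequences. Each path $t\mapsto\Phi(t,\rho)$ runs from $-u$ to $u$, so $\Phi^*$ is the identity on this row. Since $\Phi^*$ commutes with the differentials, the lemma follows. ∎

**Lemma 4.** *The image of $e$ in $E_n^{n,0}$ is nonzero.*

*Proof.* We use the following theorem of Borel [2, 3]. The vector space $H^*(SO(n))$ has a basis consisting of the square-free monomials in certain classes which are transgressive in every principal $SO(n)$-bundle.

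* If $p=2$, these are classes $x_1,\dots,x_{n-1}$ with $\deg x_i=i$, and $x_i$ transgresses to the Stiefel–Whitney class $w_{i+1}$.
* If $p$ is odd and $n=2m$, there are $m$ classes. They transgress to the first $m-1$ Pontryagin classes and to the Euler class.

We first find the characteristic classes of $\xi$. For $p=2$, the ring $H^*(BG)$ is a polynomial ring on $k$ generators of degree $1$. For odd $p$, it contains a polynomial ring on $k$ generators of degree $2$. In either case, let $L$ be the $\mathbb F_p$-span of these generators.

The sum of $\xi$ and a trivial line is the bundle of the regular representation $\mathbb R^G$. For $p=2$ it splits into real line bundles, whose classes $w_1$ run once through $L$. For odd $p$ its complexification splits into complex line bundles, whose classes $c_1$ run once through $L$. Because $L$ is an $\mathbb F_p$-vector space, Dickson's identity [13] gives
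$$
\prod_{\chi\in L}(T+\chi)=T^{p^k}+\sum_{i=0}^{k-1}D_i\,T^{p^i}. \tag{3}
$$
Here $D_i$ is a homogeneous polynomial of degree $p^k-p^i$ in the generators, and $D_0=\prod_{\chi\ne0}\chi\ne0$. Therefore $w_j(\xi)$ for $p=2$, and $c_j(\xi\otimes\mathbb C)$ for odd $p$, equals $D_i$ when $j=p^k-p^i$. It vanishes for all other $j>0$.

Suppose that $p$ is odd, so that $n$ is even. A nonzero Pontryagin class of $\xi$ of positive degree has cohomological degree at least
$$
2(p^k-p^{k-1})>p^k-1=n.
$$
Thus, for $2\le j<n$, the differential $d_j$ vanishes on all of Borel's generators. By the Leibniz rule $d_j=0$, and so $E_n^{n,0}=H^n(BG)$. Finally $e\ne0$, because $e^2=\pm c_n(\xi\otimes\mathbb C)=\pm D_0$.

Now suppose that $p=2$, so that $e=w_n=D_0$. If all the $D_i$ vanish at a point of affine $k$-space over $\overline{\mathbb F}_2$, then (3) shows that every $\chi\in L$ vanishes there, and the point is the origin. Hence $D_0,\dots,D_{k-1}$ is a homogeneous system of parameters in a polynomial ring. It is therefore a regular sequence, in any order.

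Put $B_j=H^*(BG)/(w_2,\dots,w_{j-1})$. We claim that, for $2\le j\le n$, the page $E_j$ is the free $B_j$-module on the square-free monomials in those $x_i$ for which $i\ge j-1$ or $w_{i+1}=0$.

This is true for $j=2$. Assume it for some $j<n$. The differential $d_j$ vanishes on $B_j$. It vanishes on $x_i$ for $i\ge j$ by transgressivity, and on the surviving $x_i$ with $i<j-1$ for reasons of degree. It sends $x_{j-1}$ to $w_j$. So for every monomial $M$ of the basis not involving $x_{j-1}$, we have
$$
d_jM=0,\qquad d_j(x_{j-1}M)=w_jM.
$$
If $w_j=0$, nothing changes on the next page. Otherwise $w_j$ is one of the $D_i$, and it is not a zero divisor in $B_j$. In that case passing to homology removes the monomials containing $x_{j-1}$ and replaces $B_j$ by $B_{j+1}$. This proves the claim.

The bottom row of $E_n$ is thus $H^*(BG)/(D_1,\dots,D_{k-1})$. The class $e=D_0$ is nonzero in this ring, again by regularity of the sequence. ∎

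For $n=3$, the last lemma amounts to the fact that $w_3=ab(a+b)$ is not a multiple of $w_2=a^2+ab+b^2$ in $\mathbb F_2[a,b]$.

By Lemmas 3 and 4, the class $\deg F_{0,\epsilon}$ has nonzero image under $d_n$, so it is itself nonzero. By (2) and Lemma 2, it is zero. This contradiction proves Theorem 1. ∎

The same argument applies to other shapes, and it also tells us where to find a vertex. Call an $n$-simplex *$p$-symmetric* if some group of orientation-preserving isometries, isomorphic to $(\mathbb Z/p)^k$, permutes its vertices simply transitively. In $\mathbb R^3$, every tetrahedron whose three pairs of opposite edges have equal lengths is 2-symmetric. Its vertices can be placed at
$$
(a,b,c),\quad(a,-b,-c),\quad(-a,b,-c),\quad(-a,-b,c),
$$
and the group consists of the identity and the half-turns about the coordinate axes. The tetrahedra of [1] belong to this family.

**Theorem 5.** *Let $n\ge2$, let $\Delta$ be a $p$-symmetric $n$-simplex, and let $X\subset\mathbb R^n$ be compact.*

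*(i) Let $\gamma$ be a path whose endpoints lie in different components of $\mathbb R^n\setminus X$. Let $\epsilon>0$ be smaller than the distance from either endpoint to $X$. Then $X$ has an inscribed simplex similar to $\Delta$, with circumradius at least $\epsilon$ and with a vertex within distance $\epsilon$ of $\gamma$.*

*(ii) If $X$ is a topological $(n-1)$-sphere, then the vertices of the inscribed simplices similar to $\Delta$ are dense in $X$.*

*Proof.* (i) The group fixes the centroid of $\Delta$. After a translation and a rescaling, the vertices are therefore unit vectors $v_h$ with $gv_h=v_{gh}$ and $G\subset SO(n)$. The proof of Theorem 1 used no other property of the simplex.

Only one component of $\mathbb R^n\setminus X$ is unbounded. Reversing $\gamma$ if necessary, we may assume that $\gamma(0)$ lies in a bounded component $\Omega$. Define $f$ as before. Then (1) holds, and this is all that was required of the path.

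The proof of Theorem 1 now shows that one of the maps $F_{\lambda,\epsilon}$ with $0\le\lambda\le1$, or $F_{1,s}$ with $s\ge\epsilon$, has a zero. The corresponding simplex is inscribed in $X$, and its vertex indexed by $1$ is within $\epsilon$ of $\gamma$.

(ii) By the Jordan–Brouwer theorem, each $x\in X$ lies in the closure of both components of $\mathbb R^n\setminus X$. So any ball about $x$ contains a segment joining the two components. Apply (i) to this segment, with $\epsilon$ as small as we please. ∎

**Remark 6.** The bound in Theorem 1 is attained when $X$ is a round sphere centered at $o$. The hypothesis that $X$ encloses a point cannot be dropped, since a flat $(n-1)$-disc contains no nondegenerate $n$-simplex. Nor can "dense" in Theorem 5(ii) be improved to "every point". If $X$ bounds a convex body contained in a sufficiently narrow cone with apex $x\in X$, then any two chords from $x$ make an angle less than $\pi/3$, and $x$ is a vertex of no inscribed regular simplex.

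The theorem of Blagojević and Ziegler holds for an arbitrary metric inducing the usual topology on $S^2$. Our proof uses the ambient Euclidean space, and it does not decide whether every such metric has four equidistant points.

The proof also gives nothing when $n+1$ is not a prime power. In that case every $p$-group of symmetries of the regular simplex has at least two orbits of vertices. It then fixes a nonzero vector, and the Euler class $e$ vanishes. The first dimension left open is $n=5$.

**Conjecture 7.** *For every $n\ge2$, every topological $(n-1)$-sphere in $\mathbb R^n$ has an inscribed regular $n$-simplex.*

Equation (2) and Lemma 2 hold in all dimensions. To prove the conjecture it would therefore suffice to find, for a sphere with no inscribed regular simplex, one path $\gamma$ and one size $\epsilon$ satisfying (1) for which $\deg F_{0,\epsilon}\ne0$.
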